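\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{application}[theorem]{Application}
\newtheorem*{thmprank}{Theorem \ref{Tprank}}
\newtheorem*{thmthird}{Theorem \ref{Tthird}}
\newtheorem*{thmvar}{Theorem \ref{Tvar}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\var}{var}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
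\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\calc}{\mathcal C}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newenvironment{alphabetize}{\begin{enumerate}\def\theenumi{\alph{enumi}}}{\end{enumerate}}

\begin{document}

\title{Families of curves with isogenous Jacobians in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p$, a curve can vary in moduli while its Jacobian stays in one isogeny class, so that the family has finite monodromy. We prove, for every genus and every $p$, that such a family has $p$-rank at most one, unless its members all cover a fixed curve of smaller genus and the same $p$-rank. We also prove that the Jacobian has a Newton slope in $[1/3,2/3]$, and that the slopes of some simple factor have variance at most $1/12$. The constants $1$, $1/3$ and $1/12$ are optimal. There are applications to the monodromy of subvarieties of the moduli space of curves, to finiteness of Jacobians under bounded isogeny, and to the geometry of Newton strata.
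\end{abstract}

\maketitle

\section{Introduction}

Let $\FF$ be an algebraic closure of $\FF_p$ and let $A$ be an abelian variety of dimension $g$ over $\FF$. The slopes of the Newton polygon of $A$ are numbers $0\le\lambda_1\le\dots\le\lambda_g\le 1/2$, together with the numbers $1-\lambda_i$. The $p$-rank $f$ of $A$ counts the $\lambda_i$ which are zero. The variance of the slopes is
\[
\var(A)=\frac1g\sum_{i=1}^g\Big(\frac12-\lambda_i\Big)^2 .
\]
It equals $1/4$ if $A$ is ordinary and $0$ if $A$ is supersingular.

Let $\calc\to U$ be a family of smooth projective curves of genus $g\ge2$ over a smooth connected $\FF$-curve. Call the family \emph{isogeny-constant} if the Jacobian of its geometric generic fiber is isogenous to an abelian variety $A$ defined over $\FF$. This holds exactly when the $\ell$-adic monodromy group is finite, for a prime $\ell\ne p$ \cite{Gro}, \cite[Thm.\ 2.1]{Oort74}.

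Over the complex numbers, finite monodromy forces a family of curves to be isotrivial. Moret-Bailly's families of supersingular curves of genus two show that this fails in characteristic $p$ \cite{MB}. For abelian varieties the failure is widespread: every principally polarized abelian variety with $f\le g-2$ lies on an isogeny leaf of positive dimension \cite{Oort04}. This paper studies when a curve in an isogeny leaf can consist of Jacobians. There are three main results. The first says that, apart from covers of a fixed curve, the threshold $g-2$ for abelian varieties drops to $1$ for Jacobians.

\begin{thmprank}
Suppose $\calc\to U$ is isogeny-constant, is not isotrivial, and has $p$-rank $f\ge2$. Then there is a single curve $X$, of $p$-rank $f$ and genus at most $(g+1)/2$, which is covered by every fiber. In particular, $A$ has an abelian subvariety of $p$-rank zero and dimension at least $(g-1)/2$.
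\end{thmprank}

Thus a curve of $p$-rank at least two with simple Jacobian cannot move without changing the isogeny class of its Jacobian. The other two results also apply when $f\le1$.

\begin{thmthird}
Suppose $\calc\to U$ is isogeny-constant and is not isotrivial. Then
$\lambda_{g-2}+\lambda_{g-1}+\lambda_g\ge1$, where $\lambda_0=0$. In particular, $A$ has a slope in $[1/3,2/3]$.
\end{thmthird}

\begin{thmvar}
Suppose $\calc\to U$ is isogeny-constant and is not isotrivial.
\begin{alphabetize}
\item Some simple isogeny factor $A'$ of $A$ satisfies $\var(A')\le 1/12$.
\item One has $\var(A)\le \frac16+\frac1{12g}$.
\end{alphabetize}
\end{thmvar}

Section \ref{Sexamples} shows that the hypothesis $f\ge2$ and the constants $1/3$ and $1/12$ cannot be improved. We do not know whether the covers permitted by Theorem \ref{Tprank} exist.

The starting point of this paper is the work of Achter and Pries \cite{AP08,AP11}. They show that, apart from some small cases, the components of the $p$-rank strata of the moduli spaces of curves and of hyperelliptic curves have full symplectic monodromy. Their method is degeneration, and it uses the large dimension of these strata. The theorems here show only that the monodromy is infinite, but they apply to subvarieties of any positive dimension. The closest earlier result that we know is due to Oort and de Jong \cite{OdJ}, who prove that hyperelliptic curves in an abelian variety are rigid up to translation, with supersingular exceptions. Sa\"{\i}di \cite{Saidi} and Tsuzuki \cite{Tsuzuki} prove isotriviality theorems for complete families of smooth curves, under hypotheses on the fundamental groups of the fibers and on the base respectively.

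The proofs take place in the cohomology ring of the total space $S$ of the family. Up to algebraic classes, $H^2(S)$ is the tensor product of $H^1(A)$ with $H^1$ of the base. Associativity of the cup product therefore gives quadratic relations among the triple products of classes from $H^1(A)$. These triple products form the cohomology class of the modified diagonal cycle of Gross and Schoen \cite{GS}, whose self-intersection is studied in \cite{Zhang}. The relations are analogous to those satisfied by the Johnson homomorphism \cite{Hain}. When written in an eigenbasis for Frobenius, they describe a positive measure on triples of slopes. The sum of each triple in its support lies between $1$ and $2$, and the distribution of pairs is unchanged when one slope $\lambda$ is replaced by $1-\lambda$. All three theorems follow from these two facts. Theorem \ref{Tprank} also needs a $p$-adic version of the theorem of Castelnuovo and de Franchis (Proposition \ref{PCdF}).

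The positivity of the measure is a case of the Hodge standard conjecture for abelian varieties. Milne \cite{Milne02} deduced this conjecture from the Hodge conjecture for abelian varieties with complex multiplication, which is proved in the recent preprint \cite{OpenAI}. Theorems \ref{Tprank} and \ref{Tvar} depend on that preprint, and only through Proposition \ref{Ppos}(b). Theorem \ref{Tthird} is independent of it.

\paragraph{{\bf Applications:}}
Suppose $A$ is simple with $f\ge2$, or more generally violates one of the conclusions above. Then:
\begin{enumerate}
\def\theenumi{\roman{enumi}}
\item an irreducible subvariety of $M_g$ of positive dimension has infinite monodromy if it contains a curve whose Jacobian is isogenous to $A$ (Application \ref{Amono});
\item for each $N$, only finitely many curves have a Jacobian which receives an isogeny of degree at most $N$ from $A$ (Application \ref{Afinite}).
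\end{enumerate}
In addition, many Newton strata of $M_g$ have quasi-affine finite covers (Application \ref{Aaffine}).

The paper is organized as follows. Section \ref{Sback} collects the results used from the literature. Section \ref{Stotal} derives the relations in the cohomology of the total space. The theorems about Newton polygons are proved in Section \ref{Snewton} and the theorem about the $p$-rank in Section \ref{Sprank}, which ends with examples and open questions. Section \ref{Sapp} contains the applications.

\section{Background}\label{Sback}

All varieties are defined over $\FF$, and $p$ is any prime. The coarse moduli spaces of smooth curves and of principally polarized abelian varieties are $M_g$ and $A_g$. A family is isotrivial if its map to $M_g$ is constant.

\subsection{Isogeny-constant families}

An isogeny between the generic fibers of two abelian schemes over $U$ extends over $U$. So in an isogeny-constant family, the Jacobian of every closed fiber is isogenous to $A$.

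\begin{lemma}\label{Lmodel}
Suppose $\calc\to U$ is isogeny-constant. After a finite base change, it extends to a semistable fibration $\pi:S\to B$, with $S$ and $B$ smooth and projective, which has the following properties. Let $C$ be a smooth fiber, let $J=\Jac(C)$, let $b$ be the genus of $B$, and let $\delta$ be the total number of nodes in the fibers.
\begin{alphabetize}
\item There is a morphism $u:S\to J$ whose restriction to $C$ induces multiplication by an integer $N>0$ on $J$.
\item The dual graph of every fiber is a tree.
\item The second Betti number of $S$ is $4gb+\delta+2$.
\end{alphabetize}
\end{lemma}

\begin{proof}
Choose the base change so that the family has a section and semistable reduction, and so that its generic Jacobian is isogenous to $A$ over the function field of $B$. Let $S$ be the minimal regular model. The section and the isogeny give a rational map $S\to A$, which is a morphism since $S$ is smooth. It induces an isogeny $J\to A$, and composing with a suitable isogeny $A\to J$ gives (a). The generic Jacobian has good reduction everywhere, which gives (b).

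A morphism from $S$ to an abelian variety which contracts $C$ factors through $B$. So $\dim\Alb(S)\le g+b$, and equality holds by (a). The Euler characteristic of the semistable fibration is $4(g-1)(b-1)+\delta$, and (c) follows.
\end{proof}

\begin{lemma}\label{Lcover}
Let $S\to X$ be a morphism to a smooth projective curve which is nonconstant on $C$. Then every smooth fiber covers $X$. If the family is not isotrivial, then $X$ has genus at most $(g+1)/2$.
\end{lemma}

\begin{proof}
All smooth fibers have the same degree over $X$. If $X$ has genus greater than $(g+1)/2$, then these covers are purely inseparable by the Riemann--Hurwitz formula. All smooth fibers are then isomorphic to one Frobenius twist of $X$.
\end{proof}

\subsection{An eigenbasis for Frobenius}\label{Sbasis}

Let $K_0=W(\FF)[1/p]$. Fix an isomorphism between an algebraic closure of $K_0$ and $\CC$. This gives $\CC$ a $p$-adic valuation $\ord$. For a smooth projective variety $Y$, let $H^*(Y)$ be its crystalline cohomology with scalars extended to $\CC$. This is a Weil cohomology theory with the same Betti numbers and Frobenius eigenvalues as $\ell$-adic cohomology \cite{KM}. The cup product pairing on $H^1$ of a curve is written $\pair{\ ,\ }$.

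Let $E=\{\pm1,\dots,\pm g\}$ and let $\eps_i$ be the sign of $i\in E$. By Tate's theorem \cite{Tate}, the algebra $\End(J)\otimes\RR$ is a product of matrix algebras over $\CC$ and over the real quaternions, whose sizes add up to $g$. The Rosati involution $\dagger$ is positive, so in suitable bases it is the conjugate transpose. The complex diagonal matrices then form a real subalgebra isomorphic to $\CC^g$. Its complexification has primitive idempotents
\[
e_i\in\End(J)\otimes\CC\quad(i\in E),\qquad \overline{e_i}=e_i^\dagger=e_{-i},
\]
where $\dagger$ is extended $\CC$-linearly and the bar acts on the coefficients. The trace form on $\End(J)$ is nondegenerate, so $\End(J)\otimes\CC$ acts faithfully on $H^1(C)=H^1(J)$. Thus each $e_i$ projects onto a line. Choose generators $a_i$ of these lines such that
\[
\pair{a_i,a_{-i}}=\eps_i,\qquad \pair{a_i,a_j}=0\ \text{ if } j\ne-i .
\]
Put $a_i^\vee=\eps_ia_{-i}$. Then $\pair{a_i,a_i^\vee}=1$ and $\pair{a_i^\vee,a_{-i}^\vee}=\eps_i$.

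Let $\FF_q$ be a finite field over which all the varieties, morphisms and divisors under discussion are defined, including all endomorphisms of $J$. Frobenius is central in $\End(J)$, so $a_i$ is an eigenvector. Its eigenvalue $\alpha_i$ satisfies $\alpha_i\alpha_{-i}=q$. Number the basis so that $\ord(\alpha_i)/\ord(q)=\lambda_i$ for $1\le i\le g$.

\subsection{Positivity}

The next theorem combines \cite{OpenAI} with \cite[Thm.\ 7.1]{Milne99} and \cite[\S3]{Milne02}.

\begin{theorem}\label{Tstandard}
Let $Y$ be an abelian variety of dimension $n$ over $\FF$, with ample class $L$.
\begin{alphabetize}
\item If $2r\le n$, then $(-1)^rL^{n-2r}xy$ is a positive definite form on the $\QQ$-space of primitive algebraic classes of codimension $r$ in $\ell$-adic cohomology.
\item For a model of $Y$ over $\FF_q$, the rank of the group of cycles of codimension $r$ modulo numerical equivalence is the multiplicity of $q^r$ as a Frobenius eigenvalue on $H^{2r}$.
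\end{alphabetize}
\end{theorem}

Let $C_1,\dots,C_{2r}$ be smooth projective curves. Let $\mathcal Z$ be the $\QQ$-space of algebraic classes in $H^1(C_1)\otimes\dots\otimes H^1(C_{2r})$, and let $\psi$ be the tensor product of the $2r$ pairings $\pair{\ ,\ }$.

\begin{proposition}\label{Ppos}
The form $\psi$ is rational and positive definite on $\mathcal Z$ when {\rm(a)} $r=1$, and when {\rm(b)} $r=2$. In these cases $\mathcal Z\otimes\CC$ embeds in cohomology, and $\psi(z,\bar z)>0$ for every nonzero $z\in\mathcal Z\otimes\CC$.
\end{proposition}

\begin{proof}
If $r=1$, then $\psi$ is the negative of the intersection form, and the claim is the Hodge index theorem on $C_1\times C_2$.

Suppose $r=2$. Let $Y$ be the product of the four Jacobians, with the product $L$ of their principal polarizations. The isomorphisms $H^1(C_m)\cong H^1(\Jac(C_m))$ are algebraic in both directions, and so is the projector from $H^*(Y)$ to the tensor product of these four spaces. In any Weil cohomology this tensor product is primitive, and on it $L^{n-4}xy$ is a fixed positive rational multiple of $\psi(x,y)$. Represent $x\in\mathcal Z$ by a cycle on $Y$ to which the projector has been applied. Theorem \ref{Tstandard}(a) gives $\psi(x,x)\ge0$, with equality only if this cycle is numerically trivial.

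It remains to show that a numerically trivial cycle has zero crystalline class. Choose cycles which form a basis modulo numerical equivalence. Their classes are linearly independent, and no nonzero combination of them is orthogonal to all cycles. By Theorem \ref{Tstandard}(b) they span the generalized eigenspace for $q^2$, which contains every cycle class. This proves the claim. The last assertion holds because $\psi$ has a positive definite rational Gram matrix on $\mathcal Z$.
\end{proof}

\subsection{Logarithmic classes}\label{Slog}

Let $Y$ be smooth, connected and projective, with function field $K$. An element of the Tate module $T_p\Pic(Y)$ is represented by a sequence $(y_n)_{n\ge1}$ in $K^\times$ such that $y_{n+1}/y_n$ is a $p^n$-th power and the divisor of $y_n$ is divisible by $p^n$. Each $y_n$ matters only modulo $p^n$-th powers. Locally $y_n$ is a unit times a $p^n$-th power, so its order at every divisorial valuation of $K$ is divisible by $p^n$.

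We use the following facts about the de Rham--Witt complex \cite[I.3, II.3, II.5]{Illusie}. The forms $d\log[y_n]$ define a closed element of $H^0(Y,W\Omega^1)$, whose image in $H^0(Y,\Omega^1)$ is $d\log y_1$. This gives a functorial embedding of $V_p(Y)=T_p\Pic(Y)\otimes\QQ$ in $H^1(Y)$, which identifies $V_p(Y)\otimes_{\QQ_p}\CC$ with the part of slope one. The group $H^0(Y,W\Omega^2)$ is torsion-free, and the slope spectral sequence degenerates modulo torsion. So this group embeds in $H^2(Y)$, compatibly with products. Consequently:
\begin{equation}\label{Ewedge}
\text{if $(y_n)$ and $(y_n')$ have cup product zero in $H^2(Y)$, then } d\log y_1\wedge d\log y'_1=0 .
\end{equation}

\section{Cohomology of the total space}\label{Stotal}

In Sections \ref{Stotal}, \ref{Snewton} and \ref{Smain}, the family $\calc\to U$ is isogeny-constant and not isotrivial. The notation is that of Lemma \ref{Lmodel} and Section \ref{Sbasis}.

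\subsection{Preliminary intersection results}

The map $s=N^{-1}u^*:H^1(C)\to H^1(S)$ is a section of restriction to $C$. We write $a$ for $s(a)$, and $\beta$ for $\pi^*\beta$ when $\beta\in H^1(B)$. Define $\pi_*:H^3(S)\to H^1(B)$ by $\pair{\pi_*y,\beta}=\int_Sy\beta$. For $x\in H^2(S)$ and $i,j,k\in E$, put
\[
t_k(x)=\pi_*(xa_k),\qquad t_{ijk}=\pi_*(a_ia_ja_k),\qquad D_i=\eps_ia_ia_{-i}.
\]
Let $F$ be the class of a fiber. Then $D_i=D_{-i}$, $D_i^2=0$, $D_iF=1$ and $t_{\pm i}(D_i)=0$. The class $D_i$ is a real divisor class, because $N^2D_i$ is the pullback of the real divisor class on $J$ attached to the symmetric idempotent $e_i+e_{-i}$. Likewise $\Theta=D_1+\dots+D_g$ is $N^{-2}$ times the pullback of the theta divisor.

\begin{lemma}\label{Lnormal}
One can choose $u$ so that $t_k(\Theta)=0$ for all $k\in E$.
\end{lemma}

\begin{proof}
One may replace $u$ by the sum of a positive multiple of $u$ and a morphism which factors through $B$. This replaces $s$ by $s+\pi^*\phi$, where $\phi:H^1(C)\to H^1(B)$ is induced by an arbitrary element of $\Hom(\Jac(B),J)\otimes\QQ$. The class $\pi_*(aa'a'')$ changes by
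\[
\pair{a,a'}\phi(a'')+\pair{a',a''}\phi(a)+\pair{a'',a}\phi(a').
\]
Summing over $(a,a')=(a_i,a_{-i})$ with $1\le i\le g$ shows that the map $a''\mapsto\pi_*(\Theta a'')$ changes by $(g-1)\phi$. This map is induced by a rational divisor class on $C\times B$, so a suitable $\phi$ makes it zero.
\end{proof}

Fix such a $u$. Each node $\nu$ separates its fiber into two connected curves; let $Z_\nu$ be one of them. Then $Z_\nu^2=-1$ and $Z_\nu F=0$. Also $Z_\nu Z_{\nu'}=0$ if $\nu\ne\nu'$, since $Z_{\nu'}$ contains both or neither of the components through $\nu$.

\begin{lemma}\label{Ldecomp}
Suppose $x,y\in H^2(S)$ satisfy $xF=yF=0$. Then, for some $c\in\CC$,
\begin{align}
x&=\sum_{k\in E}a_k^\vee\,t_k(x)-\sum_\nu(xZ_\nu)Z_\nu+cF, \label{Edecomp}\\
-xy&=\sum_{k\in E}\eps_k\pair{t_k(x),t_{-k}(y)}+\sum_\nu(xZ_\nu)(yZ_\nu). \label{Eproduct}
\end{align}
\end{lemma}

\begin{proof}
One has $(a\beta)(a'\beta')=-\pair{a,a'}\pair{\beta,\beta'}$. So the products $a\beta$ span a nondegenerate subspace $W\subset H^2(S)$ of dimension $4gb$, which is orthogonal to every curve in a fiber. The same formula shows that $\sum_ka_k^\vee t_k(x)$ and $x$ have the same product with every $a_k\beta$. Thus their difference is orthogonal to $W$ and to $F$. By Lemma \ref{Lmodel}(c), the classes orthogonal to $W$ and $F$ form a space of dimension $\delta+1$. The classes $F$ and $Z_\nu$ are therefore a basis of it, which proves \eqref{Edecomp}. Multiplying by $y$ gives \eqref{Eproduct}.
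\end{proof}

\subsection{Three positive quantities}

For $i,j,k\in E$ and a real divisor class $x$ on $S$, define
\begin{align*}
Q_k(x)&=\eps_k\pair{t_k(x),t_{-k}(x)},\\
v_{ij}&=\eps_i\eps_j\sum_\nu(a_ia_jZ_\nu)(a_{-i}a_{-j}Z_\nu),\\
n_{ijk}&=\eps_i\eps_j\eps_k\pair{t_{ijk},t_{-i,-j,-k}}.
\end{align*}
Each is unchanged when its indices are permuted or are all negated. Also $n_{i,-i,k}=Q_k(D_i)$.

\begin{lemma}\label{Lpos}
\begin{alphabetize}
\item One has $v_{ij}\ge0$ and $Q_k(x)\ge0$. If $Q_k(x)=0$, then $t_k(x)=0$.
\item One has $n_{ijk}\ge0$. If $n_{ijk}=0$, then $t_{ijk}=0$.
\item If $v_{ij}\ne0$, then $\alpha_i\alpha_j=q$. If $n_{ijk}\ne0$, then $\alpha_i\alpha_j\alpha_k/q$ is a Frobenius eigenvalue on $H^1(B)$.
\end{alphabetize}
\end{lemma}

\begin{proof}
The class $\mathcal P=\sum_ka_k^\vee\otimes a_k$ on $C\times S$ is a rational multiple of the K\"unneth component of type $(1,1)$ of the pullback of the Poincar\'e class. It is therefore algebraic. Let $\mathcal P_m$ be its pullback to $C^r\times S$ along the $m$-th factor. Push $\mathcal Px$ forward to $C\times B$, push $\mathcal P_1\mathcal P_2Z_\nu$ forward to $C^2$, and push $\mathcal P_1\mathcal P_2\mathcal P_3$ forward to $C^3\times B$. Up to sign, the results are
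\[
\sum_ka_k^\vee\otimes t_k(x),\qquad
\sum_{i,j}(a_ia_jZ_\nu)\,a_i^\vee\otimes a_j^\vee,\qquad
\sum_{i,j,k}a_i^\vee\otimes a_j^\vee\otimes a_k^\vee\otimes t_{ijk}.
\]
Each sum lies in the appropriate space $\mathcal Z\otimes\RR$. An individual term $z$ is obtained by applying idempotents $e_i$ on the factors $C$. So $z$ lies in $\mathcal Z\otimes\CC$, and $\bar z$ is the term with all indices negated. In the three cases, $\psi(z,\bar z)$ equals $Q_k(x)$, the contribution of $\nu$ to $v_{ij}$, and $n_{ijk}$. Parts (a) and (b) now follow from parts (a) and (b) of Proposition \ref{Ppos}.

Frobenius acts by $q^2$ on $H^4(S)$, and by $q$ on $Z_\nu$ and on $H^2(B)$. Hence $a_ia_jZ_\nu=0$ unless $\alpha_i\alpha_j=q$, and Frobenius multiplies $t_{ijk}$ by $\alpha_i\alpha_j\alpha_k/q$. This proves (c).
\end{proof}

\subsection{Main intersection result}

Call a pair or triple in $E$ \emph{admissible} if its entries have distinct absolute values. Put $Q_0(x)=\frac12\sum_\nu(xZ_\nu)^2$. For an admissible pair $(i,j)$, define
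\begin{equation}\label{Edefd}
d_{ij}=\sum_{\substack{0\le k\le g\\ k\ne|i|,|j|}}Q_k(D_i-D_j).
\end{equation}
Then $d_{ij}=d_{ji}\ge0$, and $d_{ij}$ depends only on $|i|$ and $|j|$.

\begin{proposition}\label{Pmain}
\begin{alphabetize}
\item For every admissible pair $(i,j)$,
\[
d_{ij}=v_{ij}+\sum_{k\in E,\ k\ne\pm i,\pm j}n_{ijk}.
\]
\item The numbers $d_{ij}$ are not all zero.
\end{alphabetize}
\end{proposition}

\begin{proof}
We compute $D_iD_j$ in two ways. First apply \eqref{Eproduct} to $x=a_ia_j$ and $y=a_{-i}a_{-j}$. Since $-xy=\eps_i\eps_jD_iD_j$, this gives $D_iD_j=v_{ij}+\sum_{k\in E}n_{ijk}$. The terms with $k=i$ and $k=j$ vanish. The terms with $k=-i$ and $k=-j$ are $Q_j(D_i)$ and $Q_i(D_j)$.

Next apply \eqref{Eproduct} to $x=y=D_i-D_j$. Since $-x^2=2D_iD_j$ and $t_{\pm i}(D_i)=t_{\pm j}(D_j)=0$, this gives
\begin{equation}\label{EDD}
D_iD_j=\sum_{k=0}^gQ_k(D_i-D_j)=d_{ij}+Q_j(D_i)+Q_i(D_j).
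\end{equation}
Comparing the two expressions proves (a).

Suppose every $d_{ij}$ is zero, and fix $k\in E$. By Lemma \ref{Lpos}(a), the classes $t_k(D_i)$ with $1\le i\le g$ and $i\ne|k|$ are all equal. Their sum is $t_k(\Theta)=0$, so they all vanish. By \eqref{EDD}, every $D_iD_j$ is zero, and hence $\Theta^2=0$. Thus $u(S)$ is a curve. Let $X$ be its normalization. Multiplication by $N$ on $J$ factors through $\Jac(X)$, so $X$ has genus at least $g$. This contradicts Lemma \ref{Lcover}.
\end{proof}

\section{Newton polygons}\label{Snewton}

\subsection{Slopes near one half}

The proof of the next theorem does not use Lemma \ref{Lpos}(b), and so does not use Theorem \ref{Tstandard}.

\begin{theorem}\label{Tthird}
Suppose $\calc\to U$ is isogeny-constant and is not isotrivial. Then
$\lambda_{g-2}+\lambda_{g-1}+\lambda_g\ge1$, where $\lambda_0=0$. In particular, $A$ has a slope in $[1/3,2/3]$.
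\end{theorem}

\begin{proof}
Suppose the inequality fails. In this proof, $i$, $j$ and $k$ run over distinct elements of $\{1,\dots,g\}$. Then $\lambda_i+\lambda_j<1$ and $\lambda_i+\lambda_j+\lambda_k<1$. Frobenius eigenvalues on $H^1(B)$ are algebraic integers, so $v_{ij}=n_{ijk}=0$ by Lemma \ref{Lpos}(c).

Let $T=\sum d_{ij}$. Then $T>0$ by Proposition \ref{Pmain}(b). Summing Proposition \ref{Pmain}(a) over the pairs $(i,j)$ gives $T=\sum n_{i,j,-k}$. Summing it over the pairs $(i,-j)$, and using the symmetries of $n$, gives
\[
T=\sum v_{i,-j}+\sum\big(n_{i,-j,k}+n_{i,-j,-k}\big)=\sum v_{i,-j}+2T .
\]
This is impossible, since $v_{i,-j}\ge0$.
\end{proof}

\subsection{Two inequalities}

Let $\Gamma$ be the Galois group over $\QQ$ of the field generated by the $\alpha_i$. For $\sigma\in\Gamma$ and $i\in E$, put
\[
\mu_i^\sigma=\frac12-\frac{\ord(\sigma\alpha_i)}{\ord(q)} .
\]
Then $\mu^\sigma_{-i}=-\mu^\sigma_i$. A Frobenius eigenvalue on $H^1(B)$ is an algebraic integer dividing $q$. So Lemma \ref{Lpos}(c) shows, for each $\mu=\mu^\sigma$, that
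\begin{equation}\label{Esupport}
v_{ij}\ne0\ \Longrightarrow\ \mu_i+\mu_j=0,\qquad\quad
n_{ijk}\ne0\ \Longrightarrow\ |\mu_i+\mu_j+\mu_k|\le\tfrac12 .
\end{equation}
For $1\le i\le g$, let $w_i$ be the sum of $d_{ij}$ over $1\le j\le g$ with $j\ne i$.

\begin{proposition}\label{Pineq}
\begin{alphabetize}
\item For every $\sigma\in\Gamma$, one has $\sum_{i=1}^gw_i(\mu_i^\sigma)^2\le\frac1{12}\sum_{i=1}^gw_i$.
\item For every $I\subseteq\{1,\dots,g\}$, one has $\sum_{i,j\in I,\,i\ne j}d_{ij}\le4\sum_{i\in I}\lambda_iw_i$.
\end{alphabetize}
\end{proposition}

\begin{proof}
Let $G$ be a real function on admissible ordered pairs. For an admissible triple, let $G(i,j,k)$ be the sum of $G$ over the six ordered pairs taken from the triple. Suppose that $G(i,j)\ge0$ whenever $v_{ij}\ne0$, and that $G(i,j,k)\ge0$ whenever $n_{ijk}\ne0$. Proposition \ref{Pmain}(a) and Lemma \ref{Lpos} then give
\begin{equation}\label{Etest}
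\sum_{(i,j)}d_{ij}G(i,j)=\sum_{(i,j)}v_{ij}G(i,j)+\frac16\sum_{(i,j,k)}n_{ijk}G(i,j,k)\ge0 .
\end{equation}
Since $d_{ij}$ does not depend on signs, on the left one may replace $G(i,j)$ by its average over the four pairs $(\pm i,\pm j)$.

For (a), let $\mu=\mu^\sigma$ and $G(i,j)=\frac14-3\mu_i^2-6\mu_i\mu_j$. If $\mu_j=-\mu_i$, then $G(i,j)=\frac14+3\mu_i^2$. Also $G(i,j,k)=\frac32-6(\mu_i+\mu_j+\mu_k)^2$. So \eqref{Etest} applies by \eqref{Esupport}. The average of $G$ over signs is $\frac14-3\mu_i^2$, which proves (a).

For (b), let $\mu=\mu^{\mathrm{id}}$. Let $\chi_i=\eps_i$ if $|i|\in I$ and $\chi_i=0$ otherwise, so that $\chi_i\mu_i\ge0$. Let $o_{ij}=1$ if $\chi_i\chi_j=-1$ and $o_{ij}=0$ otherwise. Take
\[
G(i,j)=\tfrac12|\chi_i|-\tfrac12o_{ij}-\chi_i\mu_i-2\chi_i\mu_j .
\]
If $\mu_j=-\mu_i$, then $G(i,j)\ge\chi_i\mu_i\ge0$. Moreover
\[
G(i,j,k)=\big(|\chi_i|+|\chi_j|+|\chi_k|-o_{ij}-o_{ik}-o_{jk}\big)-2(\chi_i+\chi_j+\chi_k)(\mu_i+\mu_j+\mu_k).
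\]
The first bracket is at least $|\chi_i+\chi_j+\chi_k|$. Indeed, equality holds if no two signs are opposite, and up to symmetry the other cases are $(1,-1,0)$ and $(1,1,-1)$, where the bracket is $1$. So \eqref{Etest} applies by \eqref{Esupport}. For positive $i$ and $j$, the average of $G$ over signs is $0$ if $i\notin I$, is $\lambda_i$ if $i\in I$ and $j\notin I$, and is $\lambda_i-\frac14$ if $i,j\in I$. This proves (b).
\end{proof}

\subsection{The variance of the slopes}

\begin{theorem}\label{Tvar}
Suppose $\calc\to U$ is isogeny-constant and is not isotrivial.
\begin{alphabetize}
\item Some simple isogeny factor $A'$ of $A$ satisfies $\var(A')\le 1/12$.
\item One has $\var(A)\le \frac16+\frac1{12g}$.
\end{alphabetize}
\end{theorem}

\begin{proof}
Let $A_i$ be a simple factor of $J$ which has $\alpha_i$ as a Frobenius eigenvalue. Its characteristic polynomial is a power of the minimal polynomial of $\alpha_i$. Hence the average of $(\mu_i^\sigma)^2$ over $\sigma\in\Gamma$ is $\var(A_i)$. Averaging Proposition \ref{Pineq}(a) gives $\sum w_i\var(A_i)\le\frac1{12}\sum w_i$. The $w_i$ are nonnegative and not all zero, so (a) follows.

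For (b), let $\mu_i=\frac12-\lambda_i$ and suppose that $\sum_{i=1}^g\mu_i^2>(2g+1)/12$. For $0\le k\le g$, let $I_k=\{1,\dots,g\}\smallsetminus\{k\}$. Since each $\mu_i^2\le1/4$, one has $\sum_{i\in I_k}\mu_i^2>|I_k|/6$ for every $k$. By \eqref{Edefd},
\[
w_i=\sum_{k:\ i\in I_k}w_{ik},\qquad\text{where }\ w_{ik}=\sum_{j\in I_k}Q_k(D_i-D_j).
\]
Let $\bar D_k$ be the mean of the $D_j$ with $j\in I_k$, and let $s_k=\sum_{j\in I_k}Q_k(D_j-\bar D_k)$. Since $Q_k$ is a positive semidefinite quadratic form,
\[
w_{ik}=s_k+|I_k|\,Q_k(D_i-\bar D_k)\ge s_k,\qquad \sum_{i\in I_k}w_{ik}=2|I_k|s_k .
\]
Some $s_k$ is positive, because some $w_i$ is. Therefore
\[
\sum_iw_i\mu_i^2\ \ge\ \sum_ks_k\sum_{i\in I_k}\mu_i^2\ >\ \sum_k\frac{|I_k|s_k}6\ =\ \frac1{12}\sum_iw_i ,
\]
which contradicts Proposition \ref{Pineq}(a).
\end{proof}

\section{The $p$-rank}\label{Sprank}

\subsection{A $p$-adic theorem of Castelnuovo--de Franchis type}

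On a complex projective surface, independent holomorphic one-forms with zero wedge product come from a curve. The next result is an analogue for classes of slope one. The classical argument is applied repeatedly, along a tower of purely inseparable quotients.

\begin{proposition}\label{PCdF}
Let $Y$ be a smooth connected projective surface. Let $V\subseteq V_p(Y)$ be a $\QQ_p$-subspace of dimension $f\ge2$ on which the cup product vanishes. Then there is a morphism from $Y$ to a smooth projective curve $X$ such that $V$ lies in the image of $V_p(X)$.
\end{proposition}

\begin{proof}
Let $K$ be the function field of $Y$ and let $T=V\cap T_p\Pic(Y)$. Represent a basis of $T$ by sequences $(y_{i,n})_n$, for $1\le i\le f$, as in Section \ref{Slog}. Since $T$ is saturated, $T/pT$ embeds in $\Pic(Y)[p]$. So the forms $\omega_i=d\log y_{i,1}$ are linearly independent over $\FF_p$. They are proportional over $K$ by \eqref{Ewedge}. Let $h=\omega_2/\omega_1$. If $h=h_1^p$, then the Cartier operator, which fixes each $\omega_i$, gives $\omega_2=h_1\omega_1$. Then $h=h^p$, which contradicts the independence. Thus $dh\ne0$.

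Let $K_m=K^{p^m}(h)$. We claim that $y_{i,n}\in K_m$ whenever $n\ge m$. This is clear for $m=0$; suppose it holds for $m$. Let $Y_m$ be a smooth projective model of $K_m$. One has $K^{p^{m+n}}\subseteq K_m^{p^n}$, and the ramification indices of $K/K_m$ divide $p^m$. So the sequence $(y_{i,m+n})_n$ defines an element of $T_p\Pic(Y_m)$. On a smooth projective model of $K$ which dominates $Y$ and $Y_m$, this element has the same pullback as $(y_{i,n})_n$. Pullback along a surjective morphism is injective on $H^2$, so these elements of $T_p\Pic(Y_m)$ have zero cup products.

By \eqref{Ewedge}, the forms $\omega_i'=d\log y_{i,m+1}\in\Omega^1_{K_m}$ are proportional. They map to the forms $\omega_i$, so they are nonzero and $\omega_2'=h\omega_1'$. They are closed, so $dh\wedge\omega'_1=0$. Therefore $dy_{i,n}\in K_m\,dh$ for all $i$ and all $n\ge m+1$. Since $h$ is not a $p$-th power, this means that $y_{i,n}\in K_m^p(h)=K_{m+1}$. The claim follows.

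The form $dh$ vanishes along only finitely many prime divisors. Hence there are infinitely many prime divisors $G\subset Y$ along which $h-c$ is a uniformizer for some $c\in\FF$. Fix one, and multiply $y_{i,n}$ by a $p^n$-th power so that it is a unit along $G$. By the claim,
\[
y_{i,n}=\sum_{0\le r<p^n}z_r^{p^n}(h-c)^r\qquad\text{with } z_r\in K .
\]
The nonzero terms have distinct orders along $G$ modulo $p^n$. So the restriction of $y_{i,n}$ to $G$ is that of $z_0^{p^n}$. Thus $T$ maps to zero in $T_p\Pic(\widetilde G)$, where $\widetilde G$ is the normalization of $G$.

Let $P$ be the largest abelian subvariety of $\Pic^0(Y)$ which maps to zero in $\Pic^0(\widetilde G)$ for all these $G$. Then $T\subseteq T_pP$, so $P\ne0$. The dual morphism $Y\to\Alb(Y)\to P^\vee$ is nonconstant and contracts infinitely many curves. Its image is therefore a curve, and the morphism factors through the normalization $X$ of that curve. The inclusion of $P$ in $\Pic^0(Y)$ then factors through $\Pic^0(X)$.
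\end{proof}

\subsection{Families of $p$-rank at least two}\label{Smain}

\begin{theorem}\label{Tprank}
Suppose $\calc\to U$ is isogeny-constant, is not isotrivial, and has $p$-rank $f\ge2$. Then there is a single curve $X$, of $p$-rank $f$ and genus at most $(g+1)/2$, which is covered by every fiber. In particular, $A$ has an abelian subvariety of $p$-rank zero and dimension at least $(g-1)/2$.
\end{theorem}

\begin{proof}
Let $I=\{1,\dots,f\}$, so that $\lambda_i=0$ for $i\in I$. By Proposition \ref{Pineq}(b), $d_{ij}=0$ for all distinct $i,j\in I$. By \eqref{Edefd}, Proposition \ref{Pmain}(a) and Lemma \ref{Lpos},
\begin{equation}\label{Evanish}
t_k(D_i)=t_k(D_j)\quad\text{and}\quad t_{-i,-j,k}=0\qquad\text{for all } k\ne\pm i,\pm j .
\end{equation}
The classes $b_j=a_{-j}$, for $j\in I$, are a basis of the part of $H^1(C)$ of slope one. By \eqref{Evanish}, the class $\gamma_j=t_{-j}(D_i)\in H^1(B)$ is the same for all $i\in I\smallsetminus\{j\}$. Frobenius multiplies it by $\alpha_{-j}$, so it also lies in the part of slope one.

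Apply \eqref{Edecomp} to $x=b_ib_j$. Here $t_i(x)=\gamma_j$ and $t_j(x)=-\gamma_i$, and all other $t_k(x)$ vanish. Frobenius multiplies $x$, $b_i\gamma_j$ and $b_j\gamma_i$ by $\alpha_{-i}\alpha_{-j}\ne q$, so the classes $F$ and $Z_\nu$ do not appear. Hence
\[
b_ib_j=b_i\gamma_j+\gamma_ib_j .
\]
In other words, the system of linear equations
\begin{equation}\label{Elinear}
aa'=a\,\gamma(a')+\gamma(a)\,a'\qquad(a,a'\in V_p(C))
\end{equation}
in the unknown $\gamma\in\Hom(V_p(C),V_p(B))$ has a solution after extension of scalars to $\CC$. Products of elements of $V_p(S)$ lie in the $\QQ_p$-space on which the absolute Frobenius acts by $p^2$. Elements of that space which are independent over $\QQ_p$ remain so over $K_0$, and hence over $\CC$. Thus \eqref{Elinear} is a system over $\QQ_p$, and it has a solution $\gamma$ over $\QQ_p$.

Since $H^2(B)$ has slope one, $\gamma(a)\gamma(a')=0$. So the cup product vanishes on
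\[
V=\{a-\gamma(a):a\in V_p(C)\}\subseteq V_p(S),
\]
and restriction to $C$ maps $V$ isomorphically onto $V_p(C)$. Proposition \ref{PCdF} gives a morphism $S\to X$ for which $V_p(X)\to V_p(C)$ is surjective. Then $C\to X$ is nonconstant, so this map is also injective, and $X$ has $p$-rank $f$. By Lemma \ref{Lcover}, every smooth fiber covers $X$ and the genus of $X$ is at most $(g+1)/2$. A complement to the image of $\Jac(X)$ in $J$ has $p$-rank zero and dimension at least $(g-1)/2$.
\end{proof}

\subsection{Examples}\label{Sexamples}

Both constructions below are known. They are included to show that the constants are optimal.

\begin{example}\label{Egenus3}
Let $g=3$, and let $(\lambda_1,\lambda_2,\lambda_3)$ be $(0,\frac12,\frac12)$ or $(\frac13,\frac13,\frac13)$. For every $p$ there is a simple abelian variety with these slopes \cite{LO}. It is isogenous to a principally polarized one, which lies in the open subset of $A_3$ formed by the Jacobians of smooth curves \cite{OU}. The two Newton strata have dimensions $4$ and $3$, and their central leaves have dimensions $3$ and $2$ \cite{Oort09}. So the isogeny leaves have dimension one \cite[Thm.\ 5.3]{Oort04}, and they give non-isotrivial isogeny-constant families of smooth curves.

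The first family has $p$-rank one and simple Jacobians. Thus Theorem \ref{Tprank} fails for $f=1$. Both families give equality in Theorem \ref{Tthird}.
\end{example}

\begin{example}\label{EAS}
Let $m$ be an odd prime and suppose $p\equiv1\bmod m$. For $t\ne0$, consider the smooth projective curve of genus $(p^2-1)(m-1)/2$ with affine equation
\[
ty^{p^2}+y^p-y=x^m .
\]
It is a $(\ZZ/p)^2$-cover of the $x$-line. Each of its $p+1$ intermediate covers of degree $p$ has the form $z^p-z=cx^m$, and so is geometrically isomorphic to $C_0:z^p-z=x^m$. Hence the family is isogeny-constant, with $A=\Jac(C_0)^{p+1}$. The fiber of the affine model at $t=0$ is smooth and has positive genus less than $g$. So the family does not have potentially good reduction there, and is not isotrivial.

The Frobenius eigenvalues of $C_0$ are, up to sign, the Gauss sums of the characters of order $m$, and these are all conjugate. By Stickelberger's theorem, each simple factor of $A$ has the slopes $1/m,\dots,(m-1)/m$ with equal multiplicities. Its variance is $(m-2)/(12m)$. Letting $m$ and $p$ grow shows that $1/12$ cannot be lowered in Theorem \ref{Tvar}(a).
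\end{example}

\subsection{Open questions about isogeny-constant families}

\begin{question}
Is every isogeny-constant family of $p$-rank at least two isotrivial?
\end{question}

By Theorem \ref{Tprank}, a counterexample would consist of covers of a fixed curve whose Prym varieties have $p$-rank zero and lie in one isogeny class. The arguments of this paper do not exclude such covers.

\begin{question}
Is $\var(A)\le1/12$ for every non-isotrivial isogeny-constant family?
\end{question}

Theorem \ref{Tvar}(a) gives this when $A$ is isogenous to a power of a simple abelian variety. The first family in Example \ref{Egenus3} has variance exactly $1/12$.

\section{Applications}\label{Sapp}

Consider the following conditions on an abelian variety $A$ of dimension $g\ge2$.
\begin{enumerate}
\item[(R1)] $f\ge2$, and every abelian subvariety of $p$-rank zero has dimension less than $(g-1)/2$.
\item[(R2)] $\lambda_{g-2}+\lambda_{g-1}+\lambda_g<1$.
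\item[(R3)] Every simple isogeny factor of $A$ has variance greater than $1/12$.
\item[(R4)] $\var(A)>\frac16+\frac1{12g}$.
\end{enumerate}
Say that $A$ satisfies (R) if it satisfies at least one of them. For example, (R1) holds if $A$ is simple with $f\ge2$, and also if $f>(g+1)/2$. By the three main theorems, an isogeny-constant family whose Jacobians satisfy (R) is isotrivial.

\subsection{Application to monodromy}

\begin{application}\label{Amono}
Let $\calc\to Z$ be a non-isotrivial family of smooth curves of genus $g\ge2$ over an irreducible variety. If the Jacobian of one closed fiber satisfies {\rm(R)}, then the $\ell$-adic monodromy group is infinite for every $\ell\ne p$.
\end{application}

\begin{proof}
Choose an irreducible curve in $Z$ through the given point on which the map to $M_g$ is nonconstant, and let $U$ be its normalization. If the monodromy group were finite, then the family over $U$ would be isogeny-constant, and hence isotrivial.
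\end{proof}

\subsection{Application to isogenies of bounded degree}

\begin{application}\label{Afinite}
Suppose $A$ satisfies {\rm(R)}, and let $N\ge1$. Up to isomorphism, only finitely many smooth curves $C$ admit an isogeny $A\to\Jac(C)$ of degree at most $N$.
\end{application}

\begin{proof}
The principal polarization of $\Jac(C)$ pulls back to a polarization of $A$ of bounded degree. Up to $\Aut(A)$ there are finitely many such polarizations \cite[Thm.\ 18.1]{Milne86}. For each of them, the maximal isotropic subgroup schemes of its kernel are parametrized by a scheme of finite type, and the quotients of $A$ by these subgroups form a constructible subset of $A_g$. Suppose the preimage of this subset in $M_g$ is infinite. Then it contains a curve. A finite cover of that curve carries a non-isotrivial isogeny-constant family, which contradicts (R).
\end{proof}

When $f\le g-2$ and $N$ is large, the same statement is false for principally polarized abelian varieties, because the isogeny leaves have positive dimension.

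\subsection{Application to Newton strata}

For a symmetric Newton polygon $\xi$, let $M_g^\xi$ and $A_g^\xi$ be the loci where the Newton polygon equals $\xi$.

\begin{application}\label{Aaffine}
Suppose $\xi$ satisfies {\rm(R2)} or {\rm(R4)}, or has $f>(g+1)/2$. Then there is a finite surjective morphism from a quasi-affine scheme to $M_g^\xi$. In particular, $M_g^\xi$ contains no complete curve.
\end{application}

\begin{proof}
Let $W$ be an irreducible component of $A_g^\xi$. By \cite[Thm.\ 5.3]{Oort04}, there is a finite surjective morphism $T\times T'\to W$ which maps each $T\times\{t'\}$ onto a central leaf and each $\{t\}\times T'$ into an isogeny leaf. A central leaf lies in an Ekedahl--Oort stratum, and these strata are quasi-affine \cite{Oort01}. So $T$ is quasi-affine.

Let $Z=M_g^\xi\times_{A_g^\xi}(T\times T')$, which is finite over $M_g^\xi$. A curve in a fiber of $Z\to T$ would give a non-isotrivial isogeny-constant family whose Jacobians satisfy (R). Hence $Z\to T$ is quasi-finite, and $Z$ is quasi-affine by Zariski's main theorem. The disjoint union of the schemes $Z$, over all $W$, is the required cover.
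\end{proof}

\end{document}
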